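\documentclass[11pt]{article}
\usepackage[a4paper,margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\ind}{\mathbf1}
\newcommand{\eps}{\epsilon}
\title{The Smallest Square Obstruction and the Worst-Case Rate\\ of Removal for Ordered Binary Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The smallest square binary pattern without a polynomial induced ordered
removal bound has order three. For an explicit $3\times3$ pattern and
$m=2^h$, we give a host of order $(10h+1)m$ with editing distance exactly
$m^2$ and exactly $2m^4$ copies. Every $2\times2$ pattern has a polynomial
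bound. We also show that the worst-case rate of removal is doubly
exponential. For every pattern, distance $\eps$ forces copy density at
least $\exp(-\exp(O(\eps^{-1}\log^2(1/\eps))))$. For every $\alpha<1$,
some fixed pattern admits density at most $\exp(-\exp(\eps^{-\alpha}))$.
\end{abstract}

\section{Introduction and main results}
Fix a binary $k\times k$ pattern $H$. A \emph{copy} of $H$ in a binary
$n\times n$ matrix $A$ consists of rows $r_1<\dots<r_k$ and columns
$c_1<\dots<c_k$ with $A(r_i,c_j)=H_{ij}$ for all $i,j$. We denote by
$N_H(A)$ the number of copies, and by $D_H(A)$ the least number of entries
that must be flipped to leave no copy. With $\dist_H(A)=D_H(A)/n^2$, the
best removal bound for $H$ is
\[
 \delta_H(\eps)=\inf\{N_H(A)/n^{2k}:\ \dist_H(A)\ge\eps\},
\]
the infimum running over all orders $n$. The bound is \emph{polynomial} if
$\delta_H(\eps)\ge c\eps^C$ for some $c,C>0$.

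Alon, Fischer and Newman \cite{AFN} asked whether it always is; see also
\cite[Problem~1.4]{ABE} and \cite[Conjecture~4.5]{GS}. Alon, Ben-Eliezer
and Fischer \cite{ABF} proved $\delta_H(\eps)>0$ with a bound of at least
wowzer type, and asked in their Section~1.3 for even an exponential bound.
Polynomial removal was refuted by a $66\times66$ pattern in \cite{OAI} and
by a $4\times4$ pattern in Wang's paper \cite{Wang}. Both constructions
have copy density $\exp(-\Theta(\eps^{-1/2}))$. We settle how small a square
obstruction can be, and how fast $\delta_H$ can decay.

Our small pattern is
\[
 H_3=\begin{pmatrix}0&1&1\\1&0&1\\0&1&1\end{pmatrix}.
\]

\begin{theorem}[Main theorem]\label{thm:small}
The least order of a square pattern with no polynomial removal bound is
three. More precisely:
\begin{enumerate}[label=(\alph*)]
\item For $h\ge1$ and $m=2^h$, the matrix $A_h$ of Section~\ref{sec:three}
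has order $(10h+1)m$ and satisfies $D_{H_3}(A_h)=m^2$ and
$N_{H_3}(A_h)=2m^4$.
\item Every $2\times2$ pattern has a polynomial removal bound.
\end{enumerate}
\end{theorem}

\begin{theorem}[Worst-case rate]\label{thm:rate}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every square pattern $H$ there is $C$ such that, for all small $\eps$,
\[
 \delta_H(\eps)\ge\exp\bigl(-\exp(C\eps^{-1}\log^2(1/\eps))\bigr).
\]
\item For every $\alpha<1$ there is a square pattern $H$ such that, for all
small $\eps$,
\[
 \delta_H(\eps)\le\exp\bigl(-\exp(\eps^{-\alpha})\bigr).
\]
\end{enumerate}
\end{theorem}

\begin{corollary}[Failure of polynomial and exponential removal]
The pattern $H_3$ has no polynomial removal bound, and some fixed pattern
has no bound of the form $\exp(-\eps^{-C})$. The infimum of the exponents
$\alpha$ for which every pattern satisfies
$\delta_H(\eps)\ge\exp(-\exp(\eps^{-\alpha}))$ for small $\eps$ is exactly $1$.
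\end{corollary}
\begin{proof}
The host $A_h$ has normalized distance $(10h+1)^{-2}$ and copy density
$2(10h+1)^{-6}4^{-h}$. This density is eventually below any fixed power of
the distance. The other assertions follow by comparing the two parts of
Theorem~\ref{thm:rate}.
\end{proof}

Sections~\ref{sec:three} and \ref{sec:two} prove Theorem~\ref{thm:small},
and Section~\ref{sec:upper} proves Theorem~\ref{thm:rate}(a).
Sections~\ref{sec:arith} and \ref{sec:arithdist} construct and analyse the
hosts for Theorem~\ref{thm:rate}(b). Propagation along a tree, marker
frames, and random selection of unedited lines come from \cite{OAI} and
were developed further in \cite{Wang}. Section~\ref{sec:upper} combines the
clustering lemma of \cite{AFN} with robust interval partitions in the spirit
of \cite{ABF}. Other borrowed ideas are credited where they appear.
Throughout, a \emph{line} is a row or a column.

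\section{The three-by-three host}\label{sec:three}
\subsection{The host construction}
Take the complete binary tree of height $h$. Write $|v|$ for the depth of a
node and $\bar v$ for its parent. Left children have parity $0$ and right
children parity $1$. Nodes of equal depth are ordered from left to right.
Each node $v$ has two symbols, ordered recursively: $\op(v)$, the left
subtree, the right subtree, $\cl(v)$. Define row and column \emph{layers} by
\begin{align*}
 R_i&=\{\op(v):|v|=i\},& R_{2h+1-i}&=\{\cl(v):|v|=i\}&&(1\le i\le h),\\
 C_i&=\{\cl(v):|v|=i\}\quad(0\le i\le h),& C_{2h-i}&=\{\op(v):|v|=i\}&&(0\le i<h).
\end{align*}
A symbol of depth $i$ stands for a block of $2^{h-i}$ identical lines, so
every layer has $m$ lines. These \emph{tree} rows and columns are arranged
in symbol order.

A \emph{mode} is a pair $t=(j,\beta)$ with $1\le j\le2h$ and
$\beta\in\{0,1\}$. It determines the following sets, where the superscript
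restricts a layer to nodes of parity $\beta$.
\begin{center}
\begin{tabular}{c|ccc}\toprule
&Rows $R(t)$&Targets $T(t)$&Sources $S(t)$\\\midrule
$j\le h$&$R_j^\beta$&$C_j^\beta$&$C_{j-1}$\\
$j>h$&$R_j^\beta$&$C_j$&$C_{j-1}^\beta$\\\bottomrule
\end{tabular}
\end{center}
The rows of $A_h$ are, in order: the tree rows, two blocks $X_t,Y_t$ for
each mode in turn, and a block $Z$. The columns are, in order: blocks
$L_2,\dots,L_{2h}$, the tree columns, a block $F_*$, and a block $F_t$ for
each mode. The block $F_*$ has size $(2h+1)m$ and the other new blocks have
size $m$. Both axes therefore have $(10h+1)m$ lines.

For a tree row $x\in R_i$, put
\[
 A_h(x,\cl(w))=\ind[x\ge\op(w)],\qquad A_h(x,\op(w))=\ind[x>\cl(w)],
\]
comparing symbols. This row has a one on $L_j$ exactly when $i\ge j$, a one
on $F_*$, and a one on $F_t$ exactly when $x\in R(t)$. Rows of $X_t$ have
support $T(t)\cup F_t$, and rows of $Y_t$ have support $S(t)\cup F_t$. Rows
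of $Z$ are supported on all tree columns and $F_*$.

Each tree column is nondecreasing down the tree rows. Each tree row is
nonincreasing along any single column layer.

\subsection{The edit-distance lower bound}
\begin{proposition}\label{prop:threelower}
$D_{H_3}(A_h)\ge m^2$.
\end{proposition}
\begin{proof}
Suppose that an $H_3$-free matrix $B$ differs from $A_h$ in fewer than $m^2$
cells. Choose a uniform leaf. Select independently a uniform line from each
block on its root path and from each non-tree block. Call a selected cell
\emph{protected} if one of its lines is a non-tree line or lies in
$C_0\cup C_{2h}$. Every line is selected with probability at most $1/m$, and
the two lines of such a cell are selected independently. By the union
bound, some selection has no edited protected cell.

Let $r_j\in R_j$ and $c_j\in C_j$ be its tree lines. Then
$r_1<\dots<r_{2h}$ and $c_0>\dots>c_{2h}$. The protected cells include
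$B(r_1,c_0)=1$ and $B(r_{2h},c_{2h})=0$. Let $t$ be the mode with
$r_j\in R(t)$. The selected submatrices on
$(r_j,X_t,Y_t)\times(c_j,c_{j-1},F_t)$ and on
$(r_j,r_{j+1},Z)\times(L_{j+1},c_j,F_*)$ are
\[
 \begin{pmatrix}B(r_j,c_j)&B(r_j,c_{j-1})&1\\1&0&1\\0&1&1\end{pmatrix}
 \quad\text{and}\quad
 \begin{pmatrix}0&B(r_j,c_j)&1\\1&B(r_{j+1},c_j)&1\\0&1&1\end{pmatrix}.
\]
Neither is $H_3$. Hence $B(r_j,c_{j-1})=1$ implies $B(r_j,c_j)=1$, which
for $j<2h$ implies $B(r_{j+1},c_j)=1$. Induction gives
$B(r_{2h},c_{2h})=1$, a contradiction.
\end{proof}

\subsection{Terminal classification and exact count}
\begin{lemma}\label{lem:terminal}
The copies of $H_3$ in $A_h$ are exactly those on the blocks
\[
 (\cl(v),X_t,Y_t)\times(\op(\bar v),\cl(v),F_t),
\]
where $v$ is a leaf of parity $\beta$ and $t=(h+1,\beta)$.
\end{lemma}
\begin{proof}
These blocks give $H_3$ by the entry rules. Conversely, let $r_1<r_2<r_3$
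and $c_1<c_2<c_3$ be a copy. Its columns lie in distinct blocks, and the
block of $r_2$ contains neither $r_1$ nor $r_3$.

Suppose that $r_2$, and hence $r_1$, is a tree row. Column $c_2$ has a one
above a zero on these rows, so it lies in some $L_j$ or $F_t$. In the first
case $c_1$ also lies in an $L$-block, and the two columns give opposite
strict inequalities between the layers of $r_1$ and $r_2$. In the second
case $c_3$ lies in some $F_{t'}$. Both rows then belong to $R(t')$ and agree
on $c_2$. Both cases are impossible.

Also $r_2\notin Z$, since $Z$ is the last block. Thus $r_2$ has support
$K\cup F_t$ with $K\in\{T(t),S(t)\}$, and $c_1\in K$. Suppose $c_3\in K$.
Then $r_1$ increases along a column layer, so it is not a tree row. Its
support among tree columns is another target or source set $K'$, and
\[
 c_1\in K\setminus K',\qquad c_2\in K'\setminus K,\qquad c_3\in K\cap K'.
\]
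This cannot happen for sets that are layers or parity halves of layers.
Therefore $c_3\in F_t$. It follows that $r_1\in R(t)$, $r_2\in X_t$,
$r_3\in Y_t$, $c_1\in T(t)$ and $c_2\in S(t)$.

Write $t=(j,\beta)$, and let $v,u,w$ be the nodes of $r_1,c_1,c_2$. If
$j\le h$, the first row of the copy gives $u>v$ and $w\le\bar v$. Since $u$
and $v$ have equal parity, $\bar u>\bar v\ge w$. This contradicts $c_1<c_2$.

If $j>h$, the zero at $(r_1,c_1)$ gives $\bar v\le u$, and $c_1<c_2$ gives
$u\le\bar w$. Equal parity yields $v\le w$. The one at $(r_1,c_2)$ gives
$w<v$ when $j>h+1$, and $w\le v$ when $j=h+1$. Hence $j=h+1$, $w=v$ and
$u=\bar v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}(a)]
Each of the $m$ leaves contributes $2m^3$ copies. Now set $R(t)\times F_t$
to zero for the two modes $t=(h+1,\beta)$. This changes $m^2$ cells. The
classification argument applies to the new matrix with those two sets $R(t)$
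empty, so no copy remains. Proposition~\ref{prop:threelower} gives the
matching lower bound.
\end{proof}

\section{Polynomial removal at order two}\label{sec:two}
\subsection{Step matrices and clusterings}
A \emph{step matrix} is a function $[0,1)^2\to\{0,1\}$ that is constant on
the squares of some finite uniform grid. Norms are $L^1$ norms. Let
$\Lambda_H(A)$ be the measure of the set of increasing $2k$-tuples forming
$H$. An $n\times n$ matrix, viewed as a step matrix, satisfies
\[
 N_H(A)/n^{2k}\le\Lambda_H(A)\le N_H(A)/n^{2k}+k^2/n.
\]
If $B$ is an $H$-free step matrix, then $\dist_H(A)\le\|A-B\|$: sample one
point from each grid interval of $A$.

It suffices to prove $\Lambda_H(A)\ge\tau$ whenever $\dist_H(A)\ge\eps$.
Indeed, this gives $\delta_H(\eps)\ge(\tau/2k^2)^{2k}$, by the displayed
inequality when $n\ge2k^2/\tau$ and by $N_H(A)\ge1$ otherwise. We may assume
that $\eps$ is small and $1/\eps$ is an integer.

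A \emph{$\gamma$-clustering} of an axis partitions it into classes, each a
finite union of rational intervals. One class is exceptional and has measure
at most $\gamma$. Two lines in any other class differ on a set of measure at
most $\gamma$. The following result, applied on a fine enough grid, is the
clustering lemma of \cite{AFN}; see \cite[Lemma~4.1]{ABE}.

\begin{lemma}[Alon--Fischer--Newman]\label{lem:afn}
For every $k$ there is $C_0\ge1$ with the following property. If $\gamma$ is
small and $\Lambda_H(A)<\gamma^{C_0}$ for some $k\times k$ pattern $H$, then
both axes of $A$ have $\gamma$-clusterings with at most $\gamma^{-C_0}$ classes.
\end{lemma}

\subsection{Stable repairs}
Divide $[0,1)$ into $q$ equal intervals, called \emph{bands}, and let $I(x)$
be the index of the band of $x$. For a $2\times2$ pattern $H$, call $M$
\emph{$q$-stable} if $(M(x_a,y_b))_{a,b}\ne H$ whenever $I(x_1)\le I(x_2)$
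and $I(y_1)\le I(y_2)$. A stable matrix stays $H$-free under any
rearrangement of lines within bands. Put
$P=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.

\begin{lemma}\label{lem:stable}
Let $H\in\{I_2,P\}$. There is $C_1$ such that, for $q\ge\eps^{-C_1}$, every
$H$-free step matrix $M$ is within $O(\eps)$ of a $q$-stable step matrix.
\end{lemma}
\begin{proof}
Put $\gamma=\eps^2$ and take $\gamma$-clusterings with at most
$K=\gamma^{-C_0}$ classes. Choose $C_1$ so that $K^2/q\le\gamma$.

\emph{The pattern $I_2$.} For rows $x,x'$, let $\nu(x,x')$ be the smaller
of the measures of $\{y:M(x,y)>M(x',y)\}$ and $\{y:M(x,y)<M(x',y)\}$.
Suppose that two non-exceptional classes occur in both orders. That is,
$x_1<x_1'$ and $x_2'<x_2$, with $x_1,x_2$ in one class and $x_1',x_2'$ in
the other. If $\nu(x_1,x_1')>2\gamma$, there is a column where both pairs
$(x_a,x_a')$ read $(1,0)$ and another where both read $(0,1)$. One of the
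pairs then contains $I_2$. Hence $\nu\le4\gamma$ throughout these two
classes. Two classes that do not occur in both orders share at most one
band. The mean of $\nu$ over pairs in a common band is therefore at most
$6\gamma+K^2/q\le7\gamma$.

\emph{Sort} each band as follows. Rank its rows by decreasing measure of
ones, and in each column move the ones to the highest-ranked rows. Suppose
that a column changes in a fraction $2\theta$ of the band. Then in at least
a fraction $\theta^2$ of the ordered pairs of rows, the first row has higher
rank and the column reads $(0,1)$. For a pair in rank order, such columns
have measure exactly $\nu$. By Cauchy--Schwarz, sorting all bands costs at
most $2\sqrt{7\gamma}$.

The rows of a sorted band have nested supports. A sorted row reads $(1,0)$
on two columns, taken in either order, only if some original row of its band
does. Thus sorting a band preserves $I_2$-freeness. Now sort the column
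bands in the same way, using a new clustering. This preserves containments
between rows. In the result, two lines of one band cannot take part in
$I_2$ in either order, so the result is stable.

\emph{The pattern $P$.} View the ones as edges between rows and columns. We
use a variant of the path lemma for vertex elimination \cite{RTL}. Suppose
that row $x$ and column $y$ are joined by a path whose other rows exceed $x$
and whose other columns precede $y$. Then $M(x,y)=1$. To see this, take a
shortest such path and suppose it has more than one edge. Its largest row
$r$ has two path neighbours $c<c'$, and $c$ has another path neighbour
$r'<r$. Freeness gives $M(r',c')=1$, which shortens the path.

Obtain $M_0$ from $M$ by deleting the first ones of every row and the last
ones of every column, up to measure $\eps$ in each line. Put $M'(x,y)=1$
when $x$ and $y$ are joined by a path of $M_0$ whose rows lie in bands at
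least $I(x)$ and whose columns lie in bands at most $I(y)$. Then $M'\ge M_0$,
and concatenation of paths shows that $M'$ is stable.

In each row class choose a uniform point from its first $\eps$-fraction,
and in each column class from its last $\eps$-fraction. Write
$\tilde x,\tilde y$ for the points chosen in the classes of $x,y$. For
non-exceptional classes, replace $y$ by $\tilde y$ and then $x$ by
$\tilde x$. Since $\tilde y$ has density at most $1/\eps$ for uniform $y$,
\[
 \mathbb E\iint|M(\tilde x,\tilde y)-M(x,y)|\le2\gamma+\gamma+\gamma/\eps=O(\eps),
\]
where $2\gamma$ accounts for the exceptional classes.

Outside a set of measure $O(\eps+K/q)$, the lines $x,y$ are non-exceptional,
$I(\tilde x)<I(x)$ and $I(\tilde y)>I(y)$. Suppose also that $M'(x,y)=1$.
By the definition of $M_0$, row $x$ has ones of $M$ of measure at least
$\eps>\gamma$ in the permitted columns, so it shares one with $\tilde x$.
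Similarly $y$ shares a permitted row with $\tilde y$. The path property
gives $M(\tilde x,\tilde y)=1$. Hence $\|M'\|\le\|M\|+O(\eps)$. Together
with $M'\ge M_0$ and $\|M-M_0\|\le2\eps$, this gives $\|M-M'\|=O(\eps)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}(b)]
Up to complementation, transposition and reversal of axes there are four
patterns. For the all-ones pattern, distance $\eps$ gives $\|A\|\ge\eps$,
and so $\Lambda_H(A)\ge\eps^4/4$ by convexity. For
$\left(\begin{smallmatrix}1&1\\0&0\end{smallmatrix}\right)$, move the ones
of each column to the bottom. A column changed on measure $2\theta$ has a
one above a zero on row pairs of measure at least $\theta^2$. Convexity
gives $\Lambda_H(A)\ge\frac12(\eps/2)^4$.

Let $H\in\{I_2,P\}$ and suppose that $\Lambda_H(A)$ is below a large power
of $\eps$. Take $\eps$-clusterings with at most $K=\eps^{-C_0}$ classes, and
$q=\lceil\eps^{-C_1}\rceil$. Intersect classes with bands. Merge each
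intersection of measure below $\lambda=\eps/(qK)$ into the largest
intersection in its band. Choose a uniform point in each resulting part, and
let $x^*$ be the point in the part of $x$.

For uniform $x$, the point $x^*$ is uniform, and it shares a non-exceptional
class with $x$ with probability $1-O(\eps)$. Thus $A^*(x,y)=A(x^*,y^*)$ has
expected distance $O(\eps)$ from $A$. The chosen points span a copy of $H$
with probability at most $\Lambda_H(A)/\lambda^4\le1/4$. Fix a choice with
no copy and with distance $O(\eps)$.

Rearrange each band so that its parts become intervals, in the order of
their chosen points. Since $H$ has distinct rows and distinct columns, $A^*$
becomes $H$-free. Apply Lemma~\ref{lem:stable} and undo the rearrangement.
This gives $\dist_H(A)=O(\eps)$, as required.
\end{proof}

\section{The general removal bound}\label{sec:upper}
\begin{proof}[Proof of Theorem~\ref{thm:rate}(a)]
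Let $\dist_H(A)\ge\eps$ and $\theta=\eps/60$. We apply Lemma~\ref{lem:afn}
twice. If its hypothesis fails either time, then $\Lambda_H(A)$ is already
large enough. First take $\theta$-clusterings. Call their classes
\emph{colours}; each axis has at most $K=\lceil\theta^{-C_0}\rceil$ of them.

\emph{Choice of scale.} Put $q_0=K$ and $q_{i+1}=q_i^{K^2}$. Let $\Phi_i$ be
the entropy of the colour of a uniform line, given its band among $q_i$
bands, summed over both axes. This sequence is nonincreasing and lies in
$[0,2\log K]$. Hence $\Phi_i-\Phi_{i+1}\le\theta$ for some
$i\le2\theta^{-1}\log K$. Put $q=q_i$ and $Q=q_{i+1}$, so that
\begin{equation}\label{eq:Q}
 \log\log Q=O(\eps^{-1}\log^2(1/\eps)).
\end{equation}
We use $q$ bands and $Q$ \emph{sub-bands}. Next take $\gamma$-clusterings
with $\gamma=q^{-8}$. Call their classes \emph{shades}; each axis has at
most $K'=q^{8C_0}$ of them. A \emph{part} is the intersection of a sub-band,
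a colour and a shade.

\emph{Samples.} Write $\mu_I$ for the colour distribution in an interval
$I$. A \emph{sample} of a band $I$ starts with a uniform sub-band
$J\subset I$. A colour $\sigma$ is \emph{kept} if it is non-exceptional,
$\mu_I(\sigma)\ge\theta/K$, and $\mu_J(\sigma)\ge\mu_I(\sigma)/2$. Choose
independent uniform points $x_\sigma\in J\cap\sigma$ for the kept colours,
and a spare point $x_0\in J$. Each point has density at most
$2qK/\theta\le2q^3$. The \emph{profile} of the sample records the kept
colours and the shade of each point. There are at most
$\Pi=(K'+1)^{K+1}=q^{O(K)}$ profiles.

Independently for each band on each axis, draw a profile from its
distribution, and then $k$ independent samples conditioned on that profile.
Each sample still has the original distribution. There are at most $2kq^2$
points on each axis. The following statements hold with probability
$1-o(1)$ as $\eps\to0$.
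\begin{enumerate}[label=(\roman*)]
\item The $k$ samples of each band use distinct sub-bands. Two given samples
collide with probability
$\sum_{\pi,J}\Pr(J,\pi)^2/\Pr(\pi)\le\Pi q/Q$, where $\pi$ runs over
profiles, and $Q=q^{K^2}$.
\item No point lies in an exceptional shade or in a part of measure below
$\lambda=\gamma/(QKK')$. These sets have total measure at most $2\gamma$, so
the failure probability is $O(q^5\gamma)$.
\item Corresponding points of the $k$ samples of a band agree on every
sampled point of the other axis. They share a shade, so for non-exceptional
shades each of the $O(q^4)$ comparisons fails with probability at most
$2q^3\gamma$.
\end{enumerate}

\emph{The repair.} For a line $x$ of colour $\sigma$, use the first sample
of its band. Put $x^*=x_\sigma$ if $\sigma$ is kept, and $x^*=x_0$
otherwise. Let $B(x,y)=A(x^*,y^*)$.

The function $\psi(u)=u\log u-u+1$ is nonnegative and exceeds $1/7$ on
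$[0,1/2]$. Therefore
\[
 \sum_{\sigma:\,\mu_J(\sigma)<\mu_I(\sigma)/2}\mu_I(\sigma)
 \le7\sum_\sigma\mu_I(\sigma)\,\psi\!\left(\frac{\mu_J(\sigma)}{\mu_I(\sigma)}\right).
\]
The sum on the right is the relative entropy of $\mu_J$ with respect to
$\mu_I$. Its averages over $I,J$ on the two axes add up to
$\Phi_i-\Phi_{i+1}$. So the lines whose colour is not kept have expected
total measure at most $7\theta+4\theta$.

For a uniform column $y$, on the event that its colour is kept, $y^*$ has
density at most $2$ and is independent of the row samples. On kept colours,
replacing $y$ by $y^*$ thus costs at most $\theta$. Then replacing $x$ by
$x^*$ costs at most $2\theta$ in expectation. Hence
$\mathbb E\|A-B\|\le14\theta<\eps/4$.

With probability at least $1/2$, statements (i)--(iii) hold and
$\|A-B\|<\eps$. In that case $B$ has a copy of $H$, say on rows
$x^1<\dots<x^k$. Order the $k$ samples of each band by their sub-bands.
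Replace $x^a$ by the point corresponding to $(x^a)^*$ in the $a$th sample of
its band, and treat the columns likewise. By (i) the new points increase,
and by (iii) they form $H$ in $A$.

Conditioned on their parts, the sampled points are independent and uniform
in those parts. Using (ii), we obtain
$1/2\le(2kq^2/\lambda)^{2k}\Lambda_H(A)$. Thus $\Lambda_H(A)\ge Q^{-O(k)}$,
and \eqref{eq:Q} completes the proof.
\end{proof}

\section{The arithmetic host construction}\label{sec:arith}
In Section~\ref{sec:three}, each level of the tree has twice as many nodes
as the previous one. Here the number of nodes is raised to a power greater
than one at each level. Every level carries a form of arithmetic that
survives the loss of a few nodes. This arithmetic counts the children of a
node and then rebuilds itself on the next level. The plan is loosely
modelled on self-simulation in fault-tolerant computation \cite{Gacs}.

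\subsection{Levels and entries}
Write $[N]=\{0,\dots,N-1\}$. Fix an even $\ell\ge6$ with $1-2/\ell>\alpha$,
and a prime $m_0$ that is large in terms of $\ell$. All implied constants
depend only on these. For an integer $b\ge2$, put $h=b^\ell$ and
\[
 m_i=m_0^{2^{\lfloor i/\ell\rfloor}},\qquad d_i=\ell+(i\bmod\ell),\qquad
 N_i=m_i^{d_i}\qquad(0\le i\le h).
\]
Then $N_{i+1}=m_iN_i$. Form a forest whose nodes at level $i$ have
\emph{labels} in $[N_i]$. The children of $x$ are $xm_i+y$ for $y\in[m_i]$.
When the level is fixed, we drop the subscript $i$.

Let $x_0,\dots,x_{d-1}$ be the base-$m$ digits of a label $x$, starting with
the least significant. Its \emph{accumulator} is $s=x_2+x_3m+x_4m^2$. The
\emph{views} of $x$ are the following functions with values in $[m]$:
\begin{itemize}[nosep]
\item the digits $x_0,\dots,x_4$;
\item the \emph{outputs}, which are the three digits of $(s+\tau)\bmod m^3$
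for each $\tau\in\{1,x_0,mx_0,x_0x_1\}$;
\item the \emph{code views} $\sum_jx_ju^j\bmod m$, for $u\in[3\ell]$.
\end{itemize}
Since $m_0>3\ell$, any $d$ code views define a bijection $[N]\to[m]^d$, by
the Vandermonde determinant. For two labels $p,x$ of one level, put
\[
 f(p,x)=\Bigl(p_0+\Bigl\lfloor\frac1m\sum_{j=1}^{\ell-1}p_jx_j\Bigr\rfloor\Bigr)\bmod m.
\]

Each node has two \emph{main elements}, opening and closing, and one
\emph{value element} for each view. These are the \emph{kinds} of elements.
A subtree is listed as the opening element, the value elements, the child
subtrees in order, and the closing element. Before the forest we place
\emph{tags} $(\sigma,j,v)\in[2]\times[\ell]\times[b]$.

Both axes are copies of this ordered set. The symmetric matrix $M$ has ones
exactly between the following pairs:
\begin{enumerate}[label=(E\arabic*),nosep]
\item a main element labelled $x$ and a value element of the same level, of
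kind $\phi$ and label $z$, if $\phi(x)=z_0$;
\item two value elements of one level whose labels satisfy $z_0=z'_0$;
\item an element of level $i+1$ labelled $xm_i+y$ and a main element of
level $i$ labelled $p$, if $f(p,x)\le y$;
\item a tag and itself;
\item a tag $(\sigma,j,v)$ and an element of level $i$, if the $j$th base-$b$
digit of $\lfloor(i+\sigma)/2\rfloor$ is $v$.
\end{enumerate}
Let $w$ be a multiple of $bhN_h$. Replace each element and tag by a block of
identical lines. The block size is $w$ at level $0$, $w/(hN_i)$ at level
$i\ge1$, and $w/b$ for tags. The resulting matrix, still called $M$, has
order $\Theta(w)$.

The \emph{sort} of a tag is $(\sigma,j)$. The sort of an element records its
kind, the parity of its label, its level modulo $\ell$, and whether its level
is $h$. The set of sorts does not depend on $b$.

\begin{lemma}[Few traces]\label{lem:traces}
On any $r\ge2$ columns, $M$ has at most $r^{O(1)}$ distinct rows.
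\end{lemma}
\begin{proof}
Every line has ones on at most $2\ell$ tags. Hence tag rows have $O(r)$
traces, and element rows have $r^{O(1)}$ traces on the tag columns. An
element row vanishes on the element columns unless it belongs to one of at
most $3r$ levels. Fix its level and kind. The entries (E1) and (E2) test
boundedly many numbers for equality, which gives $r^{O(1)}$ traces. Finally,
$f(p,x)\le y$ holds exactly when
\[
 um^2\le mp_0+\sum_{j=1}^{\ell-1}p_jx_j<um^2+(y+1)m\quad\text{for some }u\in[\ell].
\]
For a fixed column, these inequalities are affine in $\ell$ parameters of
the row. An arrangement of $O(r)$ hyperplanes in $\mathbb R^\ell$ has
$O(r^\ell)$ faces.
\end{proof}

\subsection{Level sets and certificates}
The next lemma uses C\'ordoba's second-moment argument for Kakeya sets \cite{Cor}.

\begin{lemma}[Level sets]\label{lem:levels}
Let $Z\subset[N]$ have density at most $\rho$. For all but an
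$O(\rho^{\ell-1})$ fraction of $x\in[N]$, the map $p\mapsto f(p,x)$ takes
every value of $[m]$ outside $Z$.
\end{lemma}
\begin{proof}
Put $e=\ell-1$. Only the first $\ell$ digits of $p$ matter. So we may
replace $Z$ by the set of vectors in $[m]^{e+1}$ all of whose extensions lie
in $Z$. Let $\mathcal B\subset[m]^e$ be the set of failing vectors
$a=(x_1,\dots,x_e)$. For each $a\in\mathcal B$ choose a level set
$S_a\subset Z$. It has $m^e$ points, one for each $p'=(p_1,\dots,p_e)$.

Let $r=\|a-a'\|_\infty\ge1$. On $S_a\cap S_{a'}$, the number
$\langle a-a',p'\rangle$ is within $m$ of a fixed residue class modulo $m^2$.
It therefore lies in $O(1)$ intervals of length $2m$. Varying a coordinate
in which $a$ and $a'$ differ by $r$ gives $|S_a\cap S_{a'}|=O(m^e/r)$.
Splitting the sum at $r=|\mathcal B|^{1/e}$ yields
\[
 \sum_{a'\in\mathcal B}|S_a\cap S_{a'}|=O(m^e|\mathcal B|^{1-1/e}).
\]
By Cauchy--Schwarz,
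\[
 \rho m^{e+1}\ge\Bigl|\bigcup_aS_a\Bigr|
 \ge\frac{(|\mathcal B|m^e)^2}{O(m^e|\mathcal B|^{2-1/e})}
 =\Omega(m^e|\mathcal B|^{1/e}).
\]
Thus $|\mathcal B|=O(\rho^em^e)$.
\end{proof}

Fix $d$. A relation between $m$ and a fixed number of labels in $[m^d]$ is
\emph{arithmetic} if it is defined by a fixed system of integer polynomial
equations with auxiliary unknowns, in the following sense. Any integer
solution implies the relation. Whenever the relation holds, there is a
solution with all unknowns at most $m^{O(1)}$ in absolute value.
Inequalities are arithmetic by the four-square theorem. Hence so are
divisions with remainder, the views, $f$, and bounded combinations of these.

A \emph{certificate} is a finite list of row and column variables of
prescribed kinds, with some row--column pairs required to have entry one.
Certain main variables are its \emph{inputs}.

Let $\Gamma\subset[N]$ omit at most a fraction $\rho$ of the labels, and let
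$\kappa>0$. A digit $v$ is \emph{popular} if $\Gamma$ omits at most a
fraction $\kappa$ of the labels with $x_0=v$. At most $\rho m/\kappa$ digits
are unpopular. A label in $\Gamma$ is \emph{readable} if fewer than $\ell$ of
its code views are unpopular. Any $\ell$ code views of a uniform label are
independent and uniform. Therefore
\begin{equation}\label{eq:readable}
 \text{all but $O((\rho/\kappa)^\ell N)$ labels of $\Gamma$ are readable.}
\end{equation}

\begin{lemma}[Certificates]\label{lem:cert}
Fix an arithmetic relation and an axis for each of its arguments. There is a
finite set of certificates such that the following hold whenever $m$ is
large, $\kappa$ is small, and $\rho\le\kappa$.
\begin{enumerate}[label=(\roman*),nosep]
\item If elements of one level of $M$ satisfy one of the certificates, then
the input labels satisfy the relation.
\item If the inputs have readable labels satisfying the relation, then one
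of the certificates can be completed in that level of $M$ using only labels
from $\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
The method is random self-reduction, as in \cite{BLR}.

\emph{Links.} Take two main variables and views $\phi,\phi'$. Join the first
to a value variable of kind $\phi$ and the second to one of kind $\phi'$.
Join the two value variables directly, or through a third value variable if
they lie on the same axis. By (E1) and (E2), this \emph{link} forces the two
views to be equal. Conversely, if both views equal $v$, then any label with
$z_0=v$ serves for all the value variables. The set $\Gamma$ contains such a
label for all but $\rho m$ digits $v$, and for every popular digit.

\emph{Normal form.} There will be one certificate for each choice of $d$
code views of each input. These views determine the labels, so the relation
becomes an arithmetic relation between their values $v_1,v_2,\dots$. Using
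extra unknowns, put each equation in one of the forms
\[
 z=1,\quad z=m,\quad z=v_j,\quad z=z',\quad z=z'+z'',\quad z=z'z'',
\]
where $z'$ and $z''$ are distinct unknowns.

Expand each unknown into boundedly many balanced base-$m$ digits, of
absolute value less than $m/2$. An equation becomes $\sum_jQ_jm^j=0$, with
each $Q_j=O(m^2)$ of degree at most two. Replace it by the carry equations
$Q_j+e_{j-1}=me_j$, in which the first and last carries are zero. Write each
carry $e_j=O(m)$ as a sum of boundedly many unknowns of absolute value less
than $m/2$.

Finally, write every unknown as a difference of two \emph{shares} in $[m]$.
Expand, move negative terms across, and add $1$ to both sides. Each equation
now equates two nonempty sums of boundedly many terms
\[
 1,\qquad v_j,\qquad a,\qquad ma,\qquad aa',
\]
where $a,a'$ are shares of different unknowns. Both sums are less than $m^3$,
so it suffices to check the equation modulo $m^3$.

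\emph{Gates.} For each term take a main row variable, its \emph{gate}. The
digits $x_0,x_1$ hold the shares or input value of the term, with $x_0$ used
if there is only one. Three outputs of the gate then give its accumulator
plus the term. Impose the following links:
\begin{itemize}[nosep]
\item between all occurrences of a share;
\item between each occurrence of $v_j$ and its input view;
\item between the outputs of a gate and the accumulator of the next gate in
its sum;
\item between the two initial accumulators of an equation, and between its
two final outputs.
\end{itemize}
These links force every equation, which proves (i).

For (ii), choose popular code views and a solution whose unknowns have
absolute value less than $m/2$. Independently for each unknown, choose a
uniform pair of shares representing it; there are more than $m/2$ pairs.
Choose the initial accumulator of each equation uniformly, and likewise all
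unused digits.

A gate holding some $v_j$ has a uniform label subject to $x_0=v_j$. It lies
outside $\Gamma$ with probability at most $\kappa$. Every other gate takes
each label with probability at most $4/N$. Every linked value other than the
$v_j$ takes each digit with probability at most $2/m$. So some gate or link
fails with probability $O(\rho+\kappa)<1$.
\end{proof}

\subsection{The forcing rules}
Rules (R1)--(R4) concern \emph{old} elements, of a level $i$, and \emph{new}
elements, of level $i+1$. Put $m=m_i$. A \emph{bracket} $x$ for a new element
$u$ is a pair of old main elements on its axis, one before $u$ and one after
it, both labelled $x$. A \emph{state} for $u$ is an old main element on the
other axis. We use the same letter for a state and its label, and write
$[u,p]$ for the entry between $u$ and $p$.

An element $u$ with bracket $x$ \emph{claims} the label $xm+y$ if two
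conditions hold. Some state $p$ has $f(p,x)=y$ and $[u,p]=1$. Moreover,
either $y=m-1$, or some state $p'$ has $f(p',x)=y+1$ and $[u,p']=0$.
\begin{enumerate}[label=(R\arabic*)]
\item If $u$ has bracket $x$ and $f(p,x)=0$, then $[u,p]=1$.
\item If $u<u'$ share a bracket and $[u,p]=1$, then $[u',p]=1$.
\item Suppose that $u<u'$ share a bracket $x$, that their sorts have opposite
parity, and that $[u,p]=1$. Then $f(p,x)\ne m-1$, and $[u',p']=1$ whenever
$f(p',x)=f(p,x)+1$.
\item If a new row and a new column claim labels for which, given their
kinds, (E1) or (E2) prescribes a one, then their entry is one.
\item A value row and a value column of level $h$ have entry zero.
\end{enumerate}

We now restate the rules using only sorts, order and entries. In each way of
violating (R1)--(R4), the conditions on old labels form an arithmetic
relation that depends only on $i\bmod\ell$. This uses $m_{i+1}\in\{m,m^2\}$.
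Replace that relation by each of its certificates in turn. Fix $\kappa$ small
enough, and $m_0$ large enough, for all these finitely many relations.

To control levels, prescribe the residues $i$ and $i+1$ modulo $\ell$ for the
old and new variables. Put $\sigma=i\bmod2$. For each $j\in[\ell]$, add a tag
row and a tag column of sort $(\sigma,j)$. Require them to have entry one
with each other and with all element variables on the opposite axis. By (E4)
and (E5), this can be done in $M$ exactly when all element variables have
the same value of $\lfloor(\text{level}+\sigma)/2\rfloor$. Equivalently, the
old variables lie in a single level and the new ones in the next.

A \emph{clause} is a binary pattern with a sort attached to each line. It is
\emph{violated} by an ordered copy having those sorts. For each violation of
a rule, list all ways to identify variables, order them, and fill in the
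unspecified sorts and entries. Add the transposed clauses. The result is a
finite list $P_1,\dots,P_T$ that does not depend on $b$ or $w$.

\begin{lemma}\label{lem:valid}
In $M$, only clauses arising from (R5) are violated.
\end{lemma}
\begin{proof}
Since $M$ is symmetric, we may ignore the transposes. The tags and
Lemma~\ref{lem:cert}(i) guarantee the stated conditions on levels and labels.
A bracket $x$ then consists of the opening and closing elements of the
parent of $u$. Thus $u$ has a label $xm+y$, and $[u,p]=\ind[f(p,x)\le y]$.
The index $y$ is nondecreasing along the bracket, and increases strictly when
the parity changes. This gives (R1)--(R3). An element can claim only its own
label, which gives (R4).
\end{proof}

\subsection{A single forbidden pattern}
The next lemma extends the anchor method of \cite{OAI} to a list of clauses.

\begin{lemma}[Frames]\label{lem:frames}
There is a square pattern $H$, independent of $b$ and $w$, and a square
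matrix $A$ obtained from $M$ by adding $O(1)$ \emph{frame blocks} of $w$
identical lines each, with the following properties.
\begin{enumerate}[label=(\roman*),nosep]
\item Every copy of $H$ in $A$ contains a violation of a clause in $M$.
\item Select a line from each frame block. Suppose that an edited matrix $B$
violates a clause on a set $V$ of lines of $M$. If no edited cell joins a
selected line to a selected line or to a line of $V$, then $B$ contains $H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $G$ be a large $g\times g$ matrix, chosen below. Put
\[
 H=\begin{pmatrix}G&U\\U'&P_1\oplus\dots\oplus P_T\end{pmatrix},
\]
and call the first $g$ lines on each axis \emph{anchors}. Assign a different
anchor index to each pair (clause, sort). A line of $P_t$ with sort $\varsigma$
has a single one on the anchors, at the index of $(t,\varsigma)$. This
defines $U$ and $U'$.

For each $t$, \emph{frame $t$} has a block for every line of $H$ outside
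$P_t$. These blocks keep their order, and lie before or after $M$ according
as they precede or follow $P_t$. Entries within a frame are those of $H$.
Entries between different frames are zero. A line of $M$ with sort
$\varsigma$ has ones in frame $t$ only on the anchor block of index
$(t,\varsigma)$. Both $H$ and $A$ are square, since the list of clauses is
closed under transposition. Frame $t$ completes any violation of $P_t$ to a
copy of $H$, which proves (ii).

Divide each axis of $A$ into $T+1$ classes: the anchors of each frame, and
all remaining lines. Consider a row class and a column class that are not
the anchors of one and the same frame. On any $r$ columns, their submatrix
has $r^{O(1)}$ distinct rows, with a constant independent of $g$. For the
two non-anchor classes this follows from Lemma~\ref{lem:traces}. In the other
cases it holds because a line outside the anchors of frame $t$ has ones on
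at most one of its anchor blocks. So we can fix $r$, independently of $g$,
such that none of these submatrices contains the $2^r\times r$ matrix $W$ of
all binary words.

Choose $G$ with distinct rows, distinct columns, and at least $g/3$ ones in
each line. Require also that $W$ occur in every submatrix with at least
$g/(10(T+1))$ rows and columns. A random $G$ has these properties for large
$g$. Indeed, each of the at most $4^g$ such submatrices has $\Omega(g^2)$
disjoint positions for $W$.

Consider a copy of $H$ in $A$. Call a class \emph{large} if it receives at
least $g/(10(T+1))$ lines of $G$. Each axis has a large class. Any large row
class and large column class contain $W$, so both are the anchors of one
frame $t$. Hence this frame's anchors receive at least $9g/10$ lines of $G$
on each axis, in distinct blocks. Every line of $G$ has at least two ones on
those lines, so it too is an anchor of frame $t$. By order and distinctness,
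$G$ occupies the $g$ anchor blocks in their natural positions.

A line of $P_t$ with sort $\varsigma$ has a single one on these anchors, at
the index of $(t,\varsigma)$. The only lines of $A$ with that trace are the
lines of $M$ of sort $\varsigma$. This proves (i).
\end{proof}

\section{The edit-distance lower bound for the arithmetic host}\label{sec:arithdist}
\begin{proposition}\label{prop:arith}
There is $c>0$ such that $\dist_H(A)\ge c\,h^{-\ell/(\ell-2)}$ for every $b\ge2$.
\end{proposition}
\begin{proof}
Put $\rho=c_1h^{-1/(\ell-2)}$, where $c_1$ is a small constant. Suppose that
an $H$-free matrix $B$ differs from $A$ on a set $E$ with
$|E|\le c_2\rho w^2/(bh)$, where $c_2$ is also small. We derive a
contradiction. This suffices, because $A$ has order $\Theta(w)$ and
$\rho/(bh)\ge c_1h^{-\ell/(\ell-2)}$.

\emph{Live nodes.} On both axes, select independently a uniform line from
each frame block, tag block and level-$0$ block. An edited cell joins two
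selected lines with probability at most $|E|b^2/w^2\le c_2$. Call a line
\emph{clean} if none of its cells on selected lines is edited. The expected
number of unclean lines is at most $2|E|b/w$.

A node is \emph{live} on an axis if each of its elements has a clean line
there, and \emph{dead} otherwise. Let $\eta_iN_i$ be the number of dead nodes
of level $i\ge1$, summed over both axes. Each accounts for at least
$w/(hN_i)$ unclean lines, so $\mathbb E\sum_i\eta_i\le2c_2\rho$. Fix a
selection in which all selected lines are clean and $\sum_i\eta_i\le\rho/8$.

Represent each tag and each level-$0$ element by its selected line. Represent
every other element of a live node by one clean line. By
Lemma~\ref{lem:frames}(ii), these lines violate no clause in $B$. Their
entries with the tags are unedited.

\emph{The induction.} Call $\Gamma\subset[N_i]$ \emph{realized} if there are
injections $\iota,\iota'$ from $\Gamma$ to the live row nodes and live column
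nodes of level $i$ with the following property. For $x,x'\in\Gamma$, every one
of $M$ between elements of nodes $x$ and $x'$ is also a one of $B$ between the
elements of the same kinds in $\iota(x)$ and $\iota'(x')$. The injections
need not preserve labels. Certificates prescribe only kinds and ones, so a
certificate satisfied in $M$ on labels from $\Gamma$ transfers to $B$.

We construct realized sets $\Gamma_i$, omitting a fraction $\rho_i\le\rho$ of
the labels, such that
\begin{equation}\label{eq:recursion}
 \rho_0=0,\qquad \rho_{i+1}\le\rho_i+C\rho^{\ell-1}+4\eta_{i+1},
\end{equation}
where $C$ does not depend on $c_1$. The recursion maintains $\rho_i\le\rho$,
since $Ch\rho^{\ell-1}=Cc_1^{\ell-2}\rho\le\rho/2$ for small $c_1$. Level $0$
is unedited on the selected lines, so we take $\Gamma_0=[N_0]$.

Given $\Gamma_i$, call $x\in\Gamma_i$ \emph{good} if it is readable and, for
every $y\in[m]$, some readable label $p^y$ satisfies $f(p^y,x)=y$. By
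\eqref{eq:readable} and Lemma~\ref{lem:levels}, all but $C\rho^{\ell-1}N_i$
labels of $\Gamma_i$ are good.

Fix a good $x$ and work first on the rows. Use the two main elements of
$\iota(x)$ as a bracket, and the opening elements of the nodes $\iota'(p^y)$
as states. By Lemma~\ref{lem:cert}(ii), every true condition on these labels
that occurs in a rule has a certificate in $B$. Thus $B$ obeys the rules,
with this bracket read as $x$ and these states read as $p^y$.

For an element $u$ of a live child of $\iota(x)$, let $\lambda(u)$ be the
largest $y$ with $[u,p^y]=1$ in $B$. It exists by (R1), and $u$ claims the
label $xm+\lambda(u)$. By (R2), $\lambda$ is nondecreasing. By (R3), it
increases strictly between children of opposite parity.

Suppose that $e$ of the $m$ children are dead. At least $m-2e$ children are
live and either come first or immediately follow a live child. For these
children, the intervals $[\min\lambda,\max\lambda]$ are pairwise disjoint
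subsets of $[m]$. At most $2e$ of the intervals have more than one point.
Hence, for at least $m-4e$ values of $y$, there is a live child all of whose
elements claim $xm+y$. The same argument applies to the columns.

Let $\Gamma_{i+1}$ consist of the labels $xm+y$ obtained on both axes, and map
each label to the children just found. These maps are injective. By (R4), they
realize $\Gamma_{i+1}$. Since $\iota$ and $\iota'$ are injective, each dead
child is counted at most once when we sum over $x$. This proves
\eqref{eq:recursion}.

Finally, $\rho_h<1$, so $\Gamma_h$ contains some label $x$. The value elements
of $\iota(x)$ and $\iota'(x)$ have entry one in $B$. This violates (R5).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}(b)]
Let $H$ have order $k$ and $A$ have order $n$. By Lemmas~\ref{lem:valid} and
\ref{lem:frames}(i), every copy of $H$ in $A$ uses a one between two value
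elements of level $h$. There are at most $n^2/m_h$ such cells. Therefore
\[
 N_H(A)/n^{2k}\le k^2/m_h=k^2m_0^{-2^{\lfloor h/\ell\rfloor}}.
\]
Given a small $\eps$, take the largest $b$ with $c\,h^{-\ell/(\ell-2)}\ge\eps$.
Consecutive values of $h=b^\ell$ have bounded ratio, so
$h=\Omega(\eps^{-(1-2/\ell)})$. Proposition~\ref{prop:arith} now gives
\[
 \log\log(1/\delta_H(\eps))=\Omega(\eps^{-(1-2/\ell)}).
\]
Since $1-2/\ell>\alpha$, this exceeds $\eps^{-\alpha}$ for all small $\eps$.
\end{proof}

\section{Scope of the results}
Theorem~\ref{thm:small} is optimal among square patterns. It does not decide
whether a $2\times k$ pattern with $k\ge3$ can be an obstruction. The exponent
$1$ in Theorem~\ref{thm:rate} is optimal over all patterns, but the pattern
in part (b) is large and depends on $\alpha$. We do not know whether a single
pattern attains exponent $1$, nor the exact rate of $\delta_{H_3}$.

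\begin{thebibliography}{10}
\bibitem{ABE} N. Alon and O. Ben-Eliezer, Efficient removal lemmas for
matrices, \emph{Order} 37 (2020); arXiv:1609.04235.
\bibitem{ABF} N. Alon, O. Ben-Eliezer and E. Fischer, Testing hereditary
properties of ordered graphs and matrices, FOCS 2017; arXiv:1704.02367.
\bibitem{AFN} N. Alon, E. Fischer and I. Newman, Efficient testing of
bipartite graphs for forbidden induced subgraphs, \emph{SIAM J. Comput.} 37 (2007).
\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, Self-testing/correcting with
applications to numerical problems, \emph{J. Comput. System Sci.} 47 (1993).
\bibitem{Cor} A. C\'ordoba, The Kakeya maximal function and the spherical
summation multipliers, \emph{Amer. J. Math.} 99 (1977).
\bibitem{Gacs} P. G\'acs, Reliable computation with cellular automata,
\emph{J. Comput. System Sci.} 32 (1986).
\bibitem{GS} L. Gishboliner and A. Shapira, Polynomial property testing,
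arXiv:2508.16878v1 (2025).
\bibitem{OAI} OpenAI, Polynomial removal fails for ordered binary matrices,
preprint, September 2026, github.com/openai/math.
\bibitem{RTL} D. J. Rose, R. E. Tarjan and G. S. Lueker, Algorithmic aspects
of vertex elimination on graphs, \emph{SIAM J. Comput.} 5 (1976).
\bibitem{Wang} Z. Wang, A four-by-four obstruction to polynomial removal for
ordered binary matrices, arXiv:2610.15370 (2026).
\end{thebibliography}
\end{document}
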